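\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\mathfrak p}
\newcommand{\dA}{\mathbb A}
\newcommand{\dB}{\mathbb B}
\newcommand{\dC}{\mathbb C}
\newcommand{\dD}{\mathbb D}
\newcommand{\dP}{\mathbb P}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
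\newcommand{\cX}{\mathcal X}
\newcommand{\sL}{\mathscr L}
\newcommand{\sP}{\mathscr P}
\newcommand{\sS}{\mathscr S}
\newcommand{\sfH}{\mathsf H}
\newcommand{\ri}{\mathrm i}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{The $p$-adic Waldspurger formula at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu, Zhang and Zhang proved a $p$-adic Waldspurger formula for Shimura curves
over a totally real field, at primes that split in the CM extension. We treat
all the remaining primes, with no condition on the residue characteristic, the
quaternion algebra or the ramification. The square root of the $p$-adic
$L$-function is now a section of a vector bundle on the whole character variety,
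of rank two except in one degenerate case. Its value at a character of finite
order is the pair of logarithms of two conjugate Heegner points. Near sufficiently
ramified characters we extract a scalar function, whose interpolation formula
contains a Gamma factor governed by local root numbers. Because of this factor,
the scalar statement of the split case is false in general at non-split primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $p$-adic Waldspurger formula of Liu, Zhang and Zhang \cite{LZZ} expresses a
product of logarithms of Heegner points as a value of an anticyclotomic $p$-adic
$L$-function. It extends the formula of Bertolini, Darmon and Prasanna \cite{BDP}
to Shimura curves over any totally real field $F$, with any ramification, provided
that the chosen prime $\p$ of $F$ splits in the CM extension $E$. In this article
we treat every prime that does not split.

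For $F=\dQ$ the non-split case has been studied by several authors. Kriz
\cite{Kri} introduced a Maass--Shimura operator on the supersingular locus.
Andreatta and Iovita \cite{AI} constructed a $p$-adic $L$-function and proved the
formula for odd $p$, forms of level prime to $p$, and characters sufficiently
ramified at $p$. Fan and Wan \cite{FW} extend their approach to forms that are
principal series at $p$. For CM elliptic curves see \cite{BKO,BKNO}. When the
quaternion algebra is ramified at $p$ and the local representation is
one-dimensional, a formula for the difference of two conjugate Heegner points goes
back to \cite{BD,BDIS}. Our theorems allow any $F$, any local representation and
any character. As in \cite{LZZ}, they give a single rigid analytic object on the
entire character variety.

We do not use the ordinary locus. The values of Shimura--Maass derivatives at a CM
point are Taylor coefficients in the period coordinate of the Lubin--Tate or
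Drinfeld tower. We show that the coinvariants of differential forms on the tower
under the CM torus form a vector bundle, and we compute its rank by the
Tunnell--Saito dichotomy. The idea of a vector-valued $p$-adic $L$-function is
Perrin-Riou's \cite{PR}. Our finiteness arguments are modelled on Robba's index
theory \cite{Rob} and on the compactness method of Cartan--Serre and Kiehl. For
the Drinfeld tower over $\dQ_p$, the space of forms we use is the one studied in
\cite{DLB}.

\subsection{$p$-adic Maass functions and their torus periods}

Fix a prime $p$ and a CM field $E\subset\dC_p$, with maximal totally real subfield
$F$, conjugation $c$ and quadratic character $\eta$. Let $\p$ be the induced place
of $F$. \emph{We assume that $E_\p$ is a field}, and we put
$T=E_\p^\times\subset\dC_p^\times$. Let $\dB$ be a totally definite incoherent
quaternion algebra over the ad\`eles $\dA$ of $F$, with an embedding
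$\dA_E^\infty\hookrightarrow\dB^\infty$. Let $X$ be its Shimura curve at infinite
level. Let $Y^\pm$ be the set of fixed points of $E^\times$ at which
$t\in E^\times$ acts on the tangent space by $(t/t^c)^{\pm1}$.

Let $\pi=\pi_\p\otimes\pi^\p$ be a classical irreducible representation of
$p$-adic Maass functions \cite[\S1.1]{LZZ}. Thus $\pi$ is spanned by the functions
$f^*\log_{\omega_A}$, where $A/F$ is a simple abelian variety of $\GL(2)$-type,
$\omega_A$ is a differential on $A_{\dC_p}$ which is an eigenvector for
$\End^0(A)$, and $f\colon X\to A$ runs over the modular parametrizations. Write
$\omega_\pi$ for its central character. Put $\pi^+=\pi$ and $\pi^-=\pi^\vee$, and
fix a non-zero invariant pairing $(\;,\;)_\pi$ between them.

\begin{definition}[Characters]
For $j\in\dZ$ let $\ang j$ be the character $t\mapsto(t/t^c)^j$ of $T$.
\begin{enumerate}
\item Let $\cW$ be the rigid curve of locally $F_\p$-analytic characters $\kappa$
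of $T$ that restrict to $\omega_\pi^{-1}$ on $F_\p^\times$. Near $1$ we have
$\kappa(t)=\exp(k\log(t/t^c))$, and $k$ is the \emph{weight} of $\kappa$. If
$k\in\dZ$, put
\[
\check\kappa=\kappa\ang{-k},\qquad
\Lambda_\kappa=\Hom_T(\pi_\p\otimes\check\kappa,\dC_p).
\]
The space $\Lambda_\kappa$ has dimension at most one.
\item Let $\cX$ be the union, over compact open subgroups
$V^\p\subset\dA_E^{\infty\p\times}$, of the rigid curves of locally
$F_\p$-analytic characters $\chi$ of
$E^\times\backslash\dA_E^{\infty\times}/V^\p$ that restrict to $\omega_\pi^{-1}$
on $\dA^{\infty\times}$. The weight $k$ of $\chi$ is that of $\chi_\p$. If
$k\in\dZ$, put $\check\chi(t)=\chi(t)\ang{-k}(t_\p)$.
\item Let $\cX(\pi)$ be the union of the components of $\cX$ on which
$\Hom_{E_v^\times}(\pi_v\otimes\chi_v,\dC_p)\ne0$ for all finite $v\ne\p$. We call
$\chi\in\cX(\pi)$ \emph{classical} if its weight is an integer and
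$\Lambda_{\chi_\p}\ne0$.
\end{enumerate}
\end{definition}

In \S\ref{ss:cm} we fix points $P^\pm\in Y^\pm$ and local coordinates $w_\pm$ at
them, which $t\in E^\times$ multiplies by $(t/t^c)^{\pm1}$. This property
determines a formal coordinate up to a scalar. For $\epsilon=\pm$, write the
expansion of $\phi\in\pi$ at $P^\epsilon$ as
$\sum_{j\ge0}\Theta_\epsilon^j(\phi)\,w_\epsilon^j/j!$. If $\chi\in\cX$ has
integral weight $k$ with $\epsilon k\ge0$, we put
\begin{equation}\label{eq:period}
\sP^\epsilon(\phi,\chi)=
\int_{E^\times\dA^{\infty\times}\backslash\dA_E^{\infty\times}}
\Theta_\epsilon^{|k|}(t^*\phi)\,\check\chi(t)\,dt ,
\end{equation}
for the measure of total volume one. For $k=0$ this is the $p$-adic torus period
of \cite{LZZ} over $Y^\epsilon$, that is, the logarithm of a Heegner point. For
$k\ne0$ it is a classical torus period of a Shimura--Maass derivative of the cusp
form $d\phi$.

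\subsection{The $p$-adic $L$-function}

Put $r=1$ if $\dim\pi_\p=1$, which can only happen if $\dB_\p$ is a division
algebra, and put $r=2$ otherwise. The local Shimura curve attached to $\dB_\p$ has
two distinguished CM points $x^\pm$. In \S\ref{s:bundle} we form the
$T$-coinvariants of its $\pi_\p$-isotypic differential forms. The result is a
sheaf $\cH$ on $\cW$ which depends only on local data.

\begin{theorem}[Period bundle]\label{th:bundle}
The sheaf $\cH$ is a vector bundle of rank $r$.
\begin{enumerate}
\item If $\kappa$ has integral weight $k\ne0$ of sign $\epsilon$, the $|k|$-th
Taylor coefficient of a local primitive at $x^\epsilon$ defines a surjection
$\spe_\kappa\colon\cH_\kappa\to\Lambda_\kappa$.
\item If $\kappa$ has weight $0$ and $\Lambda_\kappa\ne0$, every element of
$\cH_\kappa$ is the class of an exact form $df$. If $r=2$, the values $f(x^\pm)$
define an isomorphism
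$(\spe^+_\kappa,\spe^-_\kappa)\colon\cH_\kappa\to\Lambda_\kappa^2$. If $r=1$,
there is a root of unity $u$ such that $f(x^+)-uf(x^-)$ defines an isomorphism
$\spe^\circ_\kappa\colon\cH_\kappa\to\Lambda_\kappa$.
\item A global section of $\cH$ killed by all the maps in \textup{(1)} is zero.
\end{enumerate}
\end{theorem}

By (3), the maps in (1) do not factor through a quotient bundle of smaller rank.

Let $\cH^\pm$ be the bundle attached to $\pi^\pm$, pulled back to $\cX$ by
$\chi\mapsto\chi_\p^{\pm1}$. Let $\alpha^\natural=\alpha_\p^\natural\,
\alpha^{\natural\p}$ be the normalized matrix coefficient integral, recalled in
\S\ref{ss:notation}. For classical $\chi$, the form $\alpha_\p^\natural$ is a basis
of the tensor product of the lines $\Lambda$ attached to $(\pi^+,\chi)$ and
$(\pi^-,\chi^{-1})$. We use it to identify this product with $\dC_p$.

\begin{theorem}[$p$-adic $L$-function]\label{th:L}
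\leavevmode
\begin{enumerate}
\item For $\phi^\p\in\pi^\p$ there is a unique section $\sS(\phi^\p)$ of $\cH^+$
over $\cX$ such that
\[
\spe\bigl(\sS(\phi^\p)(\chi)\bigr)=\sP^\epsilon(\,\cdot\otimes\phi^\p,\chi)
\]
for every $\chi$ of integral weight $k\neq0$, where $\epsilon$ is the sign of $k$.
The same holds for $\pi^-$, $\cH^-$ and $\chi^{-1}$.
\item There is a unique section $\sL(\pi)$ of $\cH^+\otimes\cH^-$ over $\cX(\pi)$
such that
\[
\sS(\phi_+^\p)\otimes\sS(\phi_-^\p)=
\alpha^{\natural\p}(\phi_+^\p,\phi_-^\p)\cdot\sL(\pi)
\qquad\text{for all }\phi_\pm^\p.
\]
\item Let $\chi$ be classical of weight $k\ne0$, and put
$L^\alg(\pi,\chi)=(\spe\otimes\spe)\sL(\pi)(\chi)$. Then for every
$\iota\colon\dC_p\xrightarrow{\sim}\dC$,
\begin{equation}\label{eq:interpolation}
\iota L^\alg(\pi,\chi)=L(1/2,\pi^{(\iota)},\chi^{(\iota)})\cdot
\frac{C_E\,\zeta_F(2)\,\Omega_\iota(\chi)}{8\,L(1,\eta)\,L(1,\pi^{(\iota)},\Ad)} .
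\end{equation}
\end{enumerate}
\end{theorem}

Here $\pi^{(\iota)}$ and $\chi^{(\iota)}$ are the automorphic objects with finite
parts $\iota\pi$ and $\iota\check\chi$. The constant $C_E$ compares measures
(\S\ref{ss:notation}). The number $\Omega_\iota(\chi)\ne0$ is the period ratio
\eqref{eq:ratio}, defined in the manner of \cite{LZZ} with $dw_\pm$ in place of
the Lubin--Tate differentials.

\subsection{The $p$-adic Waldspurger formula}

If $r=1$, put $\sP^\circ=\sP^+-u\sP^-$, where $u$ is attached to the
representation in question by Theorem \ref{th:bundle}(2).

\begin{theorem}[$p$-adic Waldspurger formula]\label{th:W}
Let $\chi$ be classical of weight $0$. Let $\epsilon,\epsilon'\in\{+,-\}$ if
$r=2$, and let $\epsilon=\epsilon'=\circ$ if $r=1$. Then
$\spe^\epsilon(\sS(\phi^\p)(\chi))=\sP^\epsilon(\,\cdot\otimes\phi^\p,\chi)$, and
for all $\phi_\pm\in\pi^\pm$,
\[
\sP^\epsilon(\phi_+,\chi)\,\sP^{\epsilon'}(\phi_-,\chi^{-1})=
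(\spe^\epsilon\otimes\spe^{\epsilon'})\sL(\pi)(\chi)\cdot
\alpha^\natural(\phi_+,\phi_-;\chi).
\]
\end{theorem}

If $\chi$ has finite order and the pair $(A,\chi)$ has root number $-1$, then
$\chi$ is classical for the algebra $\dB$ prescribed by the local root numbers.
So Theorem \ref{th:W} and \cite[Theorem 1.8]{LZZ} together apply to all the
Heegner points of \cite{YZZ}, at all primes.

\subsection{Scalar $L$-functions and a Gamma factor}

Let $\vartheta(t)$ be the Teichm\"uller representative of $t/t^c$. For a
classical $\chi$ and an integer $k\ge0$, put
\[
\Gamma_\chi(k)=\prod_{j=1}^k j^{h(j)},\qquad
h(j)=\begin{cases}
1&\text{if }\varepsilon(1/2,\pi_\p,\check\chi_\p\vartheta^j)\ne
\varepsilon(1/2,\pi_\p,\check\chi_\p),\\
0&\text{otherwise.}
\end{cases}
\]
The weight is a local coordinate on $\cX$. If $\chi$ has weight $k_0$, we write
$\chi_k$ for the nearby character of weight $k$.

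\begin{theorem}[Scalar form]\label{th:scalar}
There is an open subgroup $H_0$ of the norm one group of $\dB_\p$, normalized by
$T$ and depending only on $E_\p\subset\dB_\p$, with the following property. Let
$\chi$ be classical of weight $k_0\ge0$, and suppose that $\check\chi_\p$ does not
occur in $(\pi_\p^\vee)^{H_0}$. Then there are $\Omega_p\in\dC_p^\times$, an
integer $N\ge1$ and an analytic function $\cL$ on the disc $|k-k_0|\le|N|$ such
that
\[
\cL(k)=\frac{L^\alg(\pi,\chi_k)}{\Omega_p^{\,k}\,\Gamma_\chi(k)^2}
\qquad\text{for all positive integers }k\equiv k_0 \bmod N.
\]
The number $\Omega_p$ depends only on local data at $\p$. If $k_0=0$, then
\[
\sP^+(\phi_+,\chi)\,\sP^-(\phi_-,\chi^{-1})=
\cL(0)\cdot\alpha^\natural(\phi_+,\phi_-;\chi).
\]
\end{theorem}

The hypothesis excludes only finitely many characters $\check\chi_\p$, and none if
$\pi_\p^{H_0}=0$. For a principal series $\Gamma_\chi=1$, in agreement with the
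shape of the formula in \cite{AI}. In general the factor cannot be removed.

\begin{corollary}\label{co:false}
Suppose that some character $\kappa$ of $T$ occurs in $\pi_\p^\vee$ but not in
$(\pi_\p^\vee)^{H_0}$, and that $\kappa\vartheta$ does not occur in $\pi_\p^\vee$.
Then no rigid analytic function on $\cX(\pi)$ takes the value
\[
c_1(\check\chi_\p)\,c_2(\check\chi_\p)^k\,L^\alg(\pi,\chi)
\]
at every classical $\chi$ of weight $k\ge1$, whatever the non-zero constants
$c_i(\check\chi_\p)$.
\end{corollary}

For example, let $\p$ be inert with residue field of order $q$, let $\dB_\p$ be a
division algebra, and let $\dim\pi_\p=2q^n>[\dB_\p^\times:H_0F_\p^\times]$. Such
dimensions arise from supercuspidal representations of unramified type and large
depth. Then $\pi_\p^{H_0}=0$. The $2q^n$ characters in $\pi_\p^\vee$ are not
stable under $\vartheta$, which has order $q+1$. So \cite[Theorem 1.6]{LZZ} does
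not extend to non-split primes as a statement about functions.

\begin{remark}
We consider only weight two, as do the main theorems of \cite{LZZ}. We do not
compute $H_0$ or $\Omega_p$, and we have not compared our normalizations with
those of \cite{AI,FW}. When $r=1$ the formula sees only one combination of the two
Heegner points, as in \cite{BD}.
\end{remark}

\subsection{Notation and conventions}\label{ss:notation}

\begin{itemize}
\item Global $L$-functions have no archimedean factors. Petersson pairings are
bilinear and use the Tamagawa measure.
\item The measures $dt_v$ on $F_v^\times\backslash E_v^\times$ are those of
\cite[\S1.4]{LZZ}; at archimedean places they have volume one. The constant $C_E$
is such that $C_E\prod_v dt_v$ is the Tamagawa measure.
\item After factoring $(\;,\;)_\pi$, we put
$\alpha^\natural=\prod_{v<\infty}\alpha_v^\natural$, where
\[
\alpha_v^\natural(\phi_+,\phi_-;\chi)=
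\frac{L(1,\eta_v)L(1,\pi_v,\Ad)}{\zeta_v(2)L(1/2,\pi_v,\check\chi_v)}
\int_{F_v^\times\backslash E_v^\times}(t\phi_+,\phi_-)_v\,\check\chi_v(t)\,dt_v .
\]
For $v\ne\p$ this is independent of the choice of $\iota$ and extends to an
analytic function on $\cX$ \cite[Lemma 4.6]{LZZ}. At every character,
$\alpha_v^\natural$ spans the space of bilinear forms with the same equivariance
\cite{Wal}.
\item Analytic spaces are Berkovich spaces over $\dC_p$. For a Banach space $V$
and an affinoid algebra $R$ we write $V_R=V\widehat\otimes R$. For an inductive
limit of Banach spaces we take the limit of these modules. A \emph{compact}
operator is a norm limit of operators of finite rank.
\item The \emph{$\kappa$-part} of a smooth representation of $T$ is its
$\kappa$-eigenspace. For a compact group $H$, the averaging projector is $e_H$.
\end{itemize}

\section{Arithmetic of local Shimura curves}

This section contains the geometric input. We recall the two towers in
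\S\ref{ss:towers} and place the CM points on them in \S\ref{ss:cm}. In
\S\ref{ss:wild} we invert the vector field of the CM torus on sufficiently
ramified forms, and in \S\ref{ss:cohomology} we find the characters of $T$ that
can occur in the cohomology of such forms.

\subsection{The Lubin--Tate and Drinfeld towers}\label{ss:towers}

Let $B'$ be the totally definite quaternion algebra over $F$ with the same
invariants as $\dB$ away from $\p$. Fix an embedding $E\subset B'$ and an
identification $B'\otimes\dA^{\infty\p}=\dB^{\infty\p}$ compatible with the
embeddings of $E$. Put $G=\dB_\p^\times$ and $G'=B_\p'^\times$, and let
$G^1\subset G$ be the norm one group. Write $\Pi=\pi_\p$, and let $\Pi'$ be its
Jacquet--Langlands transfer to $G'$, or $0$ if there is none. The theorem of
Tunnell and Saito \cite{Tun,Sai} says that
\begin{equation}\label{eq:TS}
\text{every smooth $\kappa\in\cW$ occurs exactly once in
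$\Pi^\vee\oplus\Pi'^\vee$,}
\end{equation}
and that $\varepsilon(1/2,\Pi,\kappa)$ decides in which summand it occurs.

Let $\cM=\varprojlim_{K\subset G}\cM_K$ be the Lubin--Tate tower if
$G=\GL_2(F_\p)$, and the Drinfeld tower otherwise. The group $G'$ acts on the left
and $G$ on the right, and the two actions of $F_\p^\times$ agree. Functions, forms
and cohomology classes on $\cM$ always come from a finite level. Fix a positive
power $a$ of a uniformizer of $F_\p$ with $\omega_\pi(a)=1$. We use the following
known results.

\begin{enumerate}
\item[(T1)] The period map $\cM\to\cD$ is a $G'$-equivariant pro-\'etale
$G$-torsor. Here $\cD=\dP^1$ in the Lubin--Tate case and
$\cD=\dP^1\setminus\dP^1(F_\p)$ in the Drinfeld case. At infinite level the two
towers are isomorphic, so $\cM$ is also a $G$-equivariant $G'$-torsor over the
other period domain $\cD'$ \cite{GH,Far,SW}.
\item[(T2)] The connected components of $\cM$ form a torsor under $F_\p^\times$,
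on which $G$ and $G'$ act through their reduced norms \cite{Str}.
\item[(T3)] The compactly supported de Rham cohomology $H^1_c(\cM/a^\dZ)$ is the
direct sum of the representations $\Pi_1\boxtimes\Pi_1'^\vee$, over the
Jacquet--Langlands pairs $(\Pi_1,\Pi_1')$ trivial on $a$. The multiplicity is two
for supercuspidal pairs and one for the others. This is
\cite[Th\'eor\`emes 0.4 and 0.6]{CDN}, with \cite{SS} for the twists of the
Steinberg representation.
\item[(T4)] In the Lubin--Tate case let $O'$ be the maximal order of $B'_\p$ and
$\varpi'$ a uniformizer with central square. There is a coordinate $y$ on $\dP^1$
such that $\varpi'$ takes $y$ to $1/y$, the disc $|y|\le1$ is stable under
$O'^\times$, and $\cM_{\GL_2(O_\p)}\to\dP^1$ has an $O'^\times$-equivariant
section over this disc \cite[\S23]{GH}.
\item[(T5)] There is a Hecke-equivariant uniformization
$B'^\times\backslash(\cM\times\dB^{\infty\p\times})\to X^{\mathrm{an}}$, which is
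an open immersion at every sufficiently small level \cite{Car,BZ}. We write
$[x,g]$ for the image of $(x,g)$.
\end{enumerate}

Functions coming from $\pi$ are invariant under $a$. From now on we divide $\cM$,
$G$, $G'$ and $T$ by $a^\dZ$ without changing notation. In particular $T$ is
compact.

\subsection{CM points and Taylor coefficients}\label{ss:cm}

The torus $T\subset G'$ has two fixed points $z^\pm\in\cD$. Choose a coordinate
$w$ on $\dP^1$ with
\[
w(z^+)=0,\qquad w(z^-)=\infty,\qquad w(t^{-1}z)=(t/t^c)\,w(z).
\]
In the Drinfeld case we scale $w$ so that it takes $\dP^1(F_\p)$ onto the norm one
group $E_\p^1$. The action of $T$ on the fibre of $\cM$ over $z^\pm$ comes from an
action of the algebra $E_\p$ on a rational Tate module. By the Skolem--Noether
theorem this fibre contains a point $x^\pm$ with $tx^\pm=x^\pm t$ for all
$t\in T$. We put $P^\pm=[x^\pm,1]$ and $w_\pm=w^{\pm1}$. The Hecke action of
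$t\in E^\times$ takes $[x,1]$ to $[t^{-1}xt,1]$, so $P^\pm$ and $w_\pm$ have the
properties stated in the introduction.

Let $\cE$ be the sheaf $Z\mapsto\Hom_G(\Pi,\cO(\cM|_Z))$ on $\cD$, with its
connection $d$, and put
\[
\cV=\Hom_G(\Pi,\Omega^1(\cM)).
\]
The group $G'$ acts by $(gf)(x)=f(g^{-1}x)$, and global vector fields on $\dP^1$
act by Lie derivatives. Let $\partial$ be the Lie derivative along $w\,d/dw$, and
let $\ri$ be contraction with this field. On forms we have $\partial=d\ri$, and
$\ri$ identifies forms with functions that vanish above $z^\pm$.

The germ of $\omega\in\cV$ at $x^\epsilon$ is
$d\bigl(\sum_{j\ge1}a_j^\epsilon(\omega)\,w_\epsilon^j/j!\bigr)$, where the
$a^\epsilon_j(\omega)$ are linear forms on $\Pi$. As $tx^\epsilon=x^\epsilon t$,
\begin{equation}\label{eq:taylor}
a_j^\epsilon(t\omega)=\ang{\epsilon j}(t)\cdot t\,a_j^\epsilon(\omega)
\qquad(t\in T),
\end{equation}
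with the contragredient action on the right.

For $\phi^\p\in\pi^\p$ and $t\in\dA_E^{\infty\times}$, we define a $G$-map
$\Phi_t$ from $\Pi$ to locally analytic functions on $\cM$ by
\[
\Phi_t(v)(x)=(v\otimes\phi^\p)([t_\p x,t^\p]).
\]
Then $d\Phi_t\in\cV$. If $\phi=v\otimes\phi^\p$, then
$\Phi_t(v)(x)=(t^*\phi)([t_\p xt_\p^{-1},1])$. Hence the expansion at $x^\epsilon$
is
\begin{equation}\label{eq:global}
\Phi_t(v)=\sum_{j\ge0}\ang{-\epsilon j}(t_\p)\,\Theta_\epsilon^j(t^*\phi)\,
w_\epsilon^j/j!.
\end{equation}

\begin{lemma}\label{le:nonzero}
Given $0\ne v\in\Pi$ and $\epsilon=\pm$, there is $\phi^\p$ such that
$d\Phi_1(v)$ has non-zero germ at $x^\epsilon$.
\end{lemma}

\begin{proof}
Take any $\phi^\p\ne0$. The image of the uniformization is Hecke stable, so it
meets every component of $X$. Thus $d(v\otimes\phi^\p)$ has non-zero germ at some
$[x,g]$. By (T2) and the density of $B'^\times$ in $G'$, we may take $x$ in the
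component of $x^\epsilon$ at the level of $v$. Now translate $\phi^\p$ by $g$.
\end{proof}

\subsection{Wild representations}\label{ss:wild}

\begin{definition}[Patch]
A \emph{patch} is a closed disc or annulus $Z\subset\cD$ whose radii are not in
$|\dC_p^\times|$, together with a reduction of the torsor $\cM$ to a compact open
subgroup $J\subset G$ over a neighbourhood of $Z$. We write $\widetilde Z\subset\cM$
for the resulting $J$-torsor over $Z$. We require its stabilizer $T_Z$ in
$T\subset G'$ to be open.
\end{definition}

For a smooth representation $\tau$ of $J$ of finite dimension, put
\[
\cO(Z,\tau)=\Hom_J(\tau,\cO(\widetilde Z)),\qquad
\Omega(Z,\tau)=\Hom_J(\tau,\Omega^1(\widetilde Z)).
\]
These are the Banach spaces of sections of free vector bundles on $Z$. We use the
same notation for affinoid parts of $Z$, including its boundary points, which are
of type $3$. Let $H^i(Z,\tau)$ be the cohomology of
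$d\colon\cO(Z,\tau)\to\Omega(Z,\tau)$.

For $t\in T$ close to $1$, the operator $\exp(\log(t/t^c)\partial)$ converges. On
each finite cover $\widetilde Z/K$ it lifts the same automorphism of $Z$ as $t$
does. The ratio of the two lifts is a homomorphism from an open subgroup of $T$ to
a finite group, so it is trivial near $1$. Therefore
\begin{equation}\label{eq:flow}
t=\exp(\log(t/t^c)\,\partial)\quad\text{on $\cO(Z,\tau)$ and $\Omega(Z,\tau)$,
for $t$ near $1$.}
\end{equation}
In particular $T_Z$ acts on $H^i(Z,\tau)$ through a finite quotient.

\begin{lemma}\label{le:open}
Let $C'$ be a complete algebraically closed extension of $\dC_p$, and let $\xi$ be
a point of $\cM_{C'}$ that is not a $C'$-point. The stabilizer of $\xi$ in $G$
contains an open subgroup of $G^1$.
\end{lemma}

\begin{proof}
The images of $\xi$ in $\cD_{C'}$ and $\cD'_{C'}$ are not $C'$-points. They have
positive radius, so their stabilizers in $G'$ and $G$ are open. By (T1), the
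closed subgroup $S\subset G'\times G$ fixing $\xi$ has open image in each factor.
The derived Lie algebra of $S$ therefore maps onto the derived Lie algebras of
$G'$ and of $G$. These are simple over $\dQ_p$. They are not isomorphic, since
exactly one of them has a non-zero nilpotent element. By Goursat's lemma the Lie
algebra of $S$ contains their product.
\end{proof}

\begin{definition}[Wild representation]
Let $Z$ be a patch and $b>0$. We call $\tau$ \emph{$b$-wild} if the following hold
at every boundary point $\zeta$ of $Z$.
\begin{enumerate}
\item For every reduced affinoid algebra $R$ and $k\in R$ with $|k|\le b$, the
operator $\partial-k$ is invertible on $\Omega(\zeta,\tau)_R$.
\item For every sufficiently thin closed annulus $Z'\subset Z$ ending at $\zeta$,
the map $d\colon\cO(Z',\tau)\to\Omega(Z',\tau)$ is bijective.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pr:wild}
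Given a patch $Z$ and $b>0$, there is an open subgroup $H\subset J\cap G^1$,
normal in $J$, such that every $\tau$ with $\tau^H=0$ is $b$-wild.
\end{proposition}

\begin{proof}
We construct a group for each boundary point $\zeta$. It then suffices to
intersect these groups and their $J$-conjugates.

Choose $\xi\in\widetilde Z$ above $\zeta$, and embed its completed residue field
in a field $C'$ as in Lemma \ref{le:open}. This gives a $C'$-point $\xi_0$, with
image $\zeta_0\in\cD(C')$. The fibre of $\cD_{C'}\to\cD$ over $\zeta$ is a circle.
For small $\gamma>0$ the disc $\dD=\{|w/w(\zeta_0)-1|\le\gamma\}$ lies in a
residue disc of that circle. We also require $2\gamma\max(b,1)<|p|^{1/(p-1)}$.

For $K$ open and normal in $J$, let $\dD_K$ be the component through $\xi_0$ of
the preimage of $\dD$ in $(\widetilde Z/K)_{C'}$. Let $H\subset J\cap G^1$ be the
common stabilizer of all the $\dD_K$. It is open, by Lemma \ref{le:open} applied
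to a point of $\varprojlim\dD_K$ above the Gauss point of $\dD$.

Take $K$ acting trivially on $\tau$. The image $\xi_K$ of $\xi$ has type $3$, so
it lies on the skeleton of an annulus with coordinate $z$. Its completed residue
field $\cK$ is a field of Laurent series in $z$. The fibre over $\xi_K$ of the
base change to $C'$ is a circle, and $\dD_K$ lies in the residue disc of $\xi_0$
in it. We parametrize this disc by $z(\xi_0)(1+\mathsf X)$ with $|\mathsf X|<1$.
Then $\dD_K$ is a disc $|\mathsf X|\le\rho_1$ with $\rho_1<1$, by the maximum
principle. Consequently each $h\in H$ fixes $\xi_K$, and $hz=z(1+\delta_h)$ with
$\delta_h\in\cK$ and $|\delta_h|\le\rho_1$.

For $g\in\cK$, the series $g(z(1+\mathsf X))\in\cK[[\mathsf X]]$ has coefficients
bounded by $|g|$. The series
\[
\lambda(\mathsf X)=\log\bigl(w(z(1+\mathsf X))/w(z)\bigr)
\]
is bounded by $2\gamma$ on a disc of radius slightly larger than $\rho_1$. It
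vanishes at $0$ and at $\delta_h$, because $h$ fixes $w$. Hence
\[
S_hg=-\int_0^{\delta_h}e^{-k\lambda(\mathsf X)}\,g(z(1+\mathsf X))\,
d\lambda(\mathsf X)
=\int_{hz}^{z}\Bigl(\frac{w(z)}{w(z')}\Bigr)^{k}g(z')\,\frac{dw(z')}{w(z')}
\]
defines a bounded $R$-linear operator on $\cK_R$. The fundamental theorem of
calculus gives
\[
(\partial-k)S_h=S_h(\partial-k)=1-h.
\]
Averaging over $h$, we find that $\partial-k$ is invertible on $(1-e_H)\cK_R$.
Contraction identifies $\Omega(\zeta,\tau)$ with the space of maps $\tau\to\cK$
equivariant for the stabilizer of $\xi_K$. If $\tau^H=0$, these maps take values
in $(1-e_H)\cK$. This proves (1).

On a thin annulus through $\xi_K$ we still have $|hz/z-1|<1$. So the integrals
$\int_{hz}^z\omega$ converge there, and the same averaging proves (2).
\end{proof}

\subsection{Cohomology of wild representations}\label{ss:cohomology}

\begin{lemma}\label{le:JL}
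Let $Z$ be a patch and let $\tau\subset\Pi|_J$ be $b$-wild for some $b$. Then
$H^0(Z,\tau)=0$, and every character of $T_Z$ that occurs in $H^1(Z,\tau)$ occurs
in $\Pi'^\vee$.
\end{lemma}

\begin{proof}
The first assertion follows from condition (2). For the second we may assume that
$\tau$ is irreducible and trivial on $K$. Let $M$ be the $\tau$-isotypic part of
the first de Rham cohomology of $\widetilde Z/K$.

A $\tau$-isotypic form $\omega$ on $\widetilde Z/K$ has a unique $\tau$-isotypic
primitive $g$ on thin annuli along the boundary. Cover $\cM_K$ by $\widetilde Z/K$
and by the union of these annuli with the complement of $\widetilde Z/K$. Then
$(\omega,0,g)$ is a \v Cech--de Rham cocycle with compact support. This defines a
$J\times T_Z$-map $M\to H^1_c(\cM)$. The class of the cocycle restricts to
$[\omega]$ on $\widetilde Z$, and to zero on the other $G$-translates of
$\widetilde Z$, which are disjoint from it. So the induced map
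$\operatorname{c-Ind}_J^GM\to H^1_c(\cM)$ is injective.

If $\kappa$ occurs in $H^1(Z,\tau)$, then $\tau\boxtimes\kappa\subset M$. As
$\operatorname{c-Ind}_J^G\tau$ maps onto $\Pi$, the representation
$\Pi\boxtimes\kappa$ is a subquotient of $H^1_c(\cM)$. We conclude by (T3).
\end{proof}

\section{The period bundle}\label{s:bundle}

Here we construct $\cH$ and prove Theorem \ref{th:bundle}. The finiteness
statement is formulated in \S\ref{ss:coinvariants}. It is proved for the
Lubin--Tate tower in \S\ref{ss:LT} and for the Drinfeld tower in \S\ref{ss:Dr}.
The specialization maps are treated in \S\ref{ss:sp}.

\subsection{Coinvariants in families}\label{ss:coinvariants}

By \cite{ST}, the locally $F_\p$-analytic characters of $O_\p$ form an open disc
over $\dC_p$, whose ring of functions is the distribution algebra. The group
$T/F_\p^\times$ has an open subgroup isomorphic to $O_\p$. After choosing a smooth
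base point, we see that $\cW$ is finite \'etale over this disc, and that
$\cO(\cW)$ is the distribution algebra of $T/F_\p^\times$.

Let $\cW_n=\Sp R_n$ be the preimages of an exhausting sequence of closed discs
about the origin. Each component of $\cW_n$ maps onto its disc. So for large $n$,
each component contains a smooth character outside any given finite set.

Let $V$ be a Banach space, or an inductive limit of Banach spaces, with commuting
actions of $T$ and $\partial$. Suppose that \eqref{eq:flow} holds on each Banach
space and that $F_\p^\times$ acts by $\omega_\pi^{-1}$. Let $\Sp R\subset\cW$ be
an affinoid open, with universal character $\kappa_R$ of weight $k\in R$. Let
$t\in T$ act on $V_R$ by $t\otimes\kappa_R(t)^{-1}$. Near $1$ this action is
$\exp(\log(t/t^c)(\partial-k))$, so it is smooth on the kernel and cokernel of
$\partial-k$. Put
\[
\sfH(V,R)=\bigl(V_R/(\partial-k)V_R\bigr)^T ,
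\]
and define $\sfH(V,\kappa)$ in the same way at a point $\kappa$. Averaging over
$T$ gives a map $v\mapsto[v]$ from $V$ to $\sfH(V,R)$, with $[tv]=\kappa_R(t)[v]$.
The fibre of $\sfH(V,R)$ at $\kappa$ is $\sfH(V,\kappa)$.

We call $V$ \emph{$R$-finite} if $V_R/(\partial-k)V_R$ is finitely generated and
$\partial-k(\kappa)$ is injective on $V$ for every $\kappa\in\Sp R$. The second
condition implies that $\partial-k$ is injective on $V_R$ with torsion-free
cokernel. As $R$ is a product of Dedekind domains, $\sfH(V,R)$ is then finite
projective.

In the next two subsections we define $T$-equivariant projective systems of spaces
$V_m$ of forms and $U_m$ of functions. They are stable under global vector fields,
and come with maps $\cV\to V_m$, $d\colon U_m\to V_m$ and $\ri\colon V_m\to U_m$.
The Taylor coefficients at $x^\pm$ of their elements lie in $(\Pi_m^\pm)^\vee$,
where the $\Pi_m^\pm\subset\Pi$ are $T$-stable subspaces of finite dimension that
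exhaust $\Pi$. An element is determined by its two Taylor series, and $\ri V_m$ is
the subspace of $U_m$ of functions vanishing at $z^\pm$.

\begin{proposition}\label{pr:finite}
For every large $n$, the following hold for all sufficiently large $m$.
\begin{enumerate}
\item The space $V_m$ is $R_n$-finite.
\item The map $\sfH(V_{m+1},R_n)\to\sfH(V_m,R_n)$ is an isomorphism of modules of
rank $r$.
\item The kernel of $d$ on $U_m$ is the space of horizontal sections of $\cE$ over
$\cD$.
\end{enumerate}
\end{proposition}

By (T2), the space in (3) has dimension $2-r$.

\begin{definition}[Period bundle]
Let $\cH$ be the sheaf on $\cW$ with $\cH(\cW_n)=\varprojlim_m\sfH(V_m,R_n)$.
\end{definition}

Comparing fibres shows that these modules are compatible with restriction. So
$\cH$ is a vector bundle of rank $r$, and each $\omega\in\cV$ gives a global
section $[\omega]$.

\subsection{The Lubin--Tate case}\label{ss:LT}

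We begin with an observation valid for both towers. Let $\zeta$ be a boundary
point of a patch $Z$. Write it as $|y|=\rho$, with $Z$ on the side $|y|\le\rho$.
In a basis, elements of $\Omega(\zeta,\tau)$ are vectors of Laurent series. Let
$P_\zeta$ be the projector onto the terms of non-negative degree. It commutes with
$y\,d/dy$, and with Laurent polynomials up to operators of finite rank. By density,
\emph{modulo compact operators} $P_\zeta$ is independent of the basis and commutes
with $\partial$ and with maps of bundles. Using a basis over $Z$, we see that
restriction followed by projection is a Fredholm map
\begin{equation}\label{eq:toeplitz}
\Omega(Z,\tau)\longrightarrow\bigoplus_\zeta P_\zeta\Omega(\zeta,\tau).
\end{equation}

\begin{lemma}\label{le:toeplitz}
Let $\tau$ be $b$-wild, and suppose that $|k|\le b$ on $\Sp R$. Then $\partial-k$
is invertible modulo compact operators on each $P_\zeta\Omega(\zeta,\tau)_R$, and
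$\Omega(Z,\tau)$ is $R$-finite.
\end{lemma}

\begin{proof}
An inverse modulo compact operators is $P_\zeta(\partial-k)^{-1}$. By
\eqref{eq:toeplitz} we also get such an inverse on $\Omega(Z,\tau)_R$. The sum of
the identity and a compact operator has finitely generated cokernel, so the same
is true of $\partial-k$. Injectivity on the fibres holds because restriction to
$\zeta$ is injective.
\end{proof}

Now let $G=\GL_2(F_\p)$. Choose $\rho>1$ close to $1$ and not in $|\dC_p^\times|$.
With $y$ as in (T4), put
\[
Z_0=\{|y|\le\rho\},\qquad Z_\infty=\varpi'Z_0,\qquad Z_1=Z_0\cap Z_\infty .
\]
The disc $Z_0$ is stable under the compact group $O'^\times$, and the section of
(T4) extends over it. This makes $Z_0$ a patch with group $J_0=\GL_2(O_\p)$.
Choose $g\in G$ such that $\widetilde Z_\infty=\varpi'\widetilde Z_0g$ meets
$\widetilde Z_0$, and put $J_\infty=g^{-1}J_0g$. Since $Z_1$ is connected,
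$\widetilde Z_1=\widetilde Z_0\cap\widetilde Z_\infty$ is a torsor over it under
$J_1=J_0\cap J_\infty$. All three patches are stable under $O'^\times$. The
boundary of $Z_1$ consists of the boundary points $\zeta_0$ and $\zeta_\infty$ of
the two discs.

Let $J_0(m)$ and $J_\infty(m)$ be the principal congruence subgroups of level
$\p^m$. For large $m$ they are normal in $J_1$, and we put
$J_1(m)=J_0(m)J_\infty(m)$. Let $\tau_{i,m}=\Pi^{J_i(m)}$. For $i=0,\infty$ we
have a $J_1$-stable decomposition $\tau_{i,m}=\tau_{1,m}\oplus\tau'_{i,m}$, where
$\tau'_{i,m}$ is the kernel of $e_{J_1(m)}$. Consider the complex in degrees $0$
and $1$
\[
C_m=\Bigl[\Omega(Z_0,\tau_{0,m})\oplus\Omega(Z_\infty,\tau_{\infty,m})
\xrightarrow{\ \delta\ }\Omega(Z_1,\tau_{1,m})\Bigr],
\]
where $\delta$ is the difference of the restrictions. Let $C_m^\cO$ be the same
complex with functions in place of forms. We define $V_m=H^0(C_m)$ and
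$U_m=H^0(C_m^\cO)$.

The three bundles involved are quotients of $\cE$. The element $\varpi'$ exchanges
the first two, and the third is their largest common quotient. So $G'$ acts on
these complexes. At $z^\pm$, the point $x^\pm$ identifies the fibre of each bundle
with the dual of a subspace of $\Pi$. Let $\Pi_m^\pm$ be the sum of these
subspaces. The complex of fibres at $z^\pm$ is a resolution of $(\Pi_m^\pm)^\vee$.

Each disc contains $z^+$ or $z^-$. Indeed, if $E_\p/F_\p$ is ramified, a
uniformizer of $E_\p$ exchanges the discs and fixes $z^\pm$. If it is unramified,
each disc is stable under multiplication of $w$ by a non-trivial root of unity of
order prime to $p$. Thus $V_m$ and $U_m$ have the properties listed in
\S\ref{ss:coinvariants}.

\begin{proof}[Proof of Proposition \ref{pr:finite} in the Lubin--Tate case]
Write $R=R_n$, and let $b$ bound $|k|$ on $\cW_n$. For an open subgroup $H$ of
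$G^1$, the space $\Pi^H$ has finite dimension, because $HF_\p^\times$ is open in
$G$. So by Proposition \ref{pr:wild}, for large $m$ the $\tau'_{i,m}$ are $b$-wild
on $Z_1$, and $\tau_{i,m+1}/\tau_{i,m}$ is $b$-wild on $Z_i$ for $i=0,1,\infty$.

(1) Apply \eqref{eq:toeplitz} to the three patches. Restriction from $Z_0$ to the
interior point $\zeta_\infty$ is compact, and so is restriction from $Z_\infty$ to
$\zeta_0$. So modulo compact operators and up to sign, $\delta$ is the projection
\[
\bigoplus_{i=0,\infty}P_{\zeta_i}\Omega(\zeta_i,\tau_{i,m})\longrightarrow
\bigoplus_{i=0,\infty}P_{\zeta_i}\Omega(\zeta_i,\tau_{1,m}).
\]
It follows that $Q_m=H^1(C_m)$ has finite dimension, and that the natural map
$V_m\to\bigoplus_iP_{\zeta_i}\Omega(\zeta_i,\tau'_{i,m})$ is Fredholm. This map
commutes with $\partial$ modulo compact operators. By Lemma \ref{le:toeplitz},
$\partial-k$ is invertible modulo compact operators on $(V_m)_R$.

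Let $(\omega_0,\omega_\infty)\in V_m$ be killed by $\partial-k(\kappa)$. Its germ
at $z^+$ is zero unless $k(\kappa)$ is a positive integer. Its germ at $z^-$ is
zero unless $k(\kappa)$ is a negative integer. So one of $\omega_0,\omega_\infty$
is zero. The other then lies in the wild summand over $Z_1$, and is zero as well.

(3) Let $(f_0,f_\infty)\in U_m$ be horizontal. Over $Z_1$, each $f_i$ vanishes on
the wild summand $\tau'_{i,m}$. So the maps $f_i\circ e_{J_i(m)}$ agree over
$Z_1$. They glue to a horizontal section of $\cE$, which is zero by (T2).

(2) Fix $m_0$, independent of $n$, such that $\tau_{i,m}/\tau_{i,m_0}$ is $1$-wild
for all $i$ and all $m\ge m_0$. Choose an open subgroup
$T_0\subset O_{E_\p}^\times$ acting trivially on $\Pi'$ and on the groups
$H^*(Z_i,\tau_{i,m_0})$. By Lemma \ref{le:JL} it acts trivially on
$H^*(Z_i,\tau_{i,m})$ for \emph{all} $m\ge m_0$. For large $n$, we can choose in
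each component of $\cW_n$ a smooth character $\kappa$ that is non-trivial on
$T_0$. By \eqref{eq:TS}, $\dim\Lambda_\kappa=1$.

We first compute the rank at $\kappa$. The factorization $\partial=d\ri$ gives an
exact triangle of the cones of
\[
\ri\colon C_m\to C_m^\cO,\qquad\partial\colon C_m\to C_m,\qquad
d\colon C_m^\cO\to C_m .
\]
The first cone has cohomology $(\Pi_m^+)^\vee\oplus(\Pi_m^-)^\vee$, in degree $0$.
The cohomology of the third has no $\kappa$-part, by the choice of $T_0$. So for
large $m$, the $\kappa$-part of the cohomology of the second is
$\Lambda_\kappa^2$, in degree $0$. Its $H^1$ is $Q_m/\partial Q_m$, which
therefore has no $\kappa$-part. As $Q_m$ has finite dimension, neither has
$\ker(\partial|Q_m)$. Its $H^0$ is an extension of $\ker(\partial|Q_m)$ by
$V_m/\partial V_m$. Hence $\dim\sfH(V_m,\kappa)=2$.

Next, $\partial-k$ is injective on $Q_m\otimes R$, since $k$ is non-constant on
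each component. So $\sfH(V_m,R)$ is the $T$-invariant part of $H^0$ of the cone of
$\partial-k$ on $(C_m)_R$. The map $C_{m+1}\to C_m$ is surjective. The two terms
$M$ of its kernel are built from the spaces $\Omega(Z_i,\tau_{i,m+1}/\tau_{i,m})$,
so they are $R$-finite. It remains to show that $\sfH(M,R)=0$, and by projectivity
it suffices to show that $\sfH(M,\kappa)=0$.

The space $M/\partial M$ is an extension of a sum of groups
$H^1(Z_i,\tau_{i,m+1}/\tau_{i,m})$ by a quotient of the fibres at $z^\pm$. The
former has no $\kappa$-part. The latter has none for large $m$: by \eqref{eq:TS},
the restriction of $\kappa$ to $O_{E_\p}^\times$ has finite multiplicity in
$\Pi^\vee$.
\end{proof}

\subsection{The Drinfeld case}\label{ss:Dr}

Now $\Pi$ has finite dimension. So $\cE$ is a vector bundle on
$\cD=\dP^1\setminus E_\p^1$, trivialized by a finite \'etale Galois cover $\cM_K$.
For $0<\rho<1$ put
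\[
Z(\rho)=\{|w-e|\ge\rho\text{ for all }e\in E_\p^1\},\qquad
V(\rho)=\Gamma(Z(\rho),\cE\otimes\Omega^1).
\]
The proof of \eqref{eq:flow} applies to $V(\rho)$. Choose a decreasing sequence
$\rho_m\to0$ outside $|\dC_p^\times|$. Put $V_m=\varinjlim_{\rho<\rho_m}V(\rho)$,
define $U_m$ likewise with functions, and put $\Pi_m^\pm=\Pi$.

\begin{proof}[Proof of Proposition \ref{pr:finite} in the Drinfeld case]
Write $R=R_n$. Part (3) holds because the spaces of horizontal sections have
finite dimension and decrease with $m$.

(1) An eigenvector of $\partial$ has zero germ at $z^+$ or at $z^-$, as before, so
it is zero. We must prove finite generation.

Take $m$ so large that $(w/e)^k=\exp(k\log(w/e))$ converges on the discs
$|w-e|<\rho_m$. Let $e$ run over a set of centres in $E_\p^1$ for these finitely
many discs. For $\rho_0<\rho_m$ close to $\rho_m$, the annuli
$\rho_0<|w-e|<\rho_m$ lie in $\cD$, and their preimages in $\cM_K$ are disjoint
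unions of open annuli. Take $\rho_0<\rho'<\rho<\rho_m$ with
$\rho,\rho'\in|\dC_p^\times|$, and let $\omega\in V(\rho)_R$.

Integrate $(w/e)^{-k}\omega$ term by term on the annuli upstairs, and average over
the Galois group. On $\rho<|w-e|<\rho_m$ this gives
\[
\omega=(\partial-k)\beta_e+\omega_e ,
\]
where the residue term $\omega_e$ extends to $\rho_0<|w-e|<\rho_m$. Fix a basis of
$\cE\otimes\Omega^1$ over $Z(\rho')$. In this basis, let $\beta$ be the sum over
$e$ of the polar parts of the Laurent series $\beta_e$. Then $\beta\in(V_m)_R$,
and $\beta_e-\beta$ extends to $\rho'\le|w-e|<\rho_m$. Therefore
\[
\psi(\omega)=\omega-(\partial-k)\beta
\]
extends to $Z(\rho')$. Every step is continuous and $R$-linear, so we have a
bounded map $\psi\colon V(\rho)_R\to V(\rho')_R$ that preserves classes in the
cokernel of $\partial-k$ on $(V_m)_R$.

Letting $\rho$ tend to $\rho_m$, we see that $V(\rho')_R$ maps onto this cokernel.
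Now fix $\rho$. The restriction $V(\rho')\to V(\rho)$ is compact, so $\psi$ is a
compact endomorphism of $V(\rho)_R$. The cokernel of $\partial-k$ is a quotient of
that of $1-\psi$, and is thus finitely generated.

(2) At any point $\kappa$, the surjection $V(\rho)\to\sfH(V_m,\kappa)$ is
continuous, since it kills the image of the Fredholm operator $1-\psi$. By Runge's
theorem $\cV$ is dense in $V(\rho)$. So the transition maps are surjective, and it
suffices to compute the rank at one smooth $\kappa$ in each component of $\cW_n$.

Put $H_m^0=\ker(d|U_m)$ and $H_m^1=V_m/dU_m$. From $\partial=d\ri$ we get an exact
sequence
\[
0\to H^0_m\to\Pi^\vee\oplus\Pi^\vee\to V_m/\partial V_m\to H^1_m\to0 .
\]
As $\cD$ is Stein, $\varprojlim H_m^1$ is the first de Rham cohomology of $\cE$.
By Poincar\'e duality and (T3), it is the linear dual of $\Pi'^{\oplus r}$. The
$\kappa$-parts of the $H_m^1$ have surjective transition maps and a limit of
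finite dimension, so they stabilize. Let $\mu$ and $\mu'$ be the multiplicities of
$\kappa$ in $\Pi^\vee$ and $\Pi'^\vee$. For large $m$,
\[
\dim\sfH(V_m,\kappa)=2\mu-(2-r)\mu+r\mu'=r
\]
by (3) and \eqref{eq:TS}.
\end{proof}

\subsection{Specialization maps}\label{ss:sp}

\begin{proof}[Proof of Theorem \ref{th:bundle}]
We have already computed the rank. If $\Lambda_\kappa\ne0$, let $v$ span the
$\check\kappa^{-1}$-eigenline of $\Pi$. Evaluation at $v$ identifies
$\Lambda_\kappa$ with $\dC_p$. Put $D=d/dw$. This is a global vector field on
$\dP^1$ that vanishes at $z^-$.

(1) By \eqref{eq:taylor}, the $\check\kappa$-component of
$a_{|k|}^\epsilon(\omega)$ depends only on the class of $\omega$ in
$\sfH(V_m,\kappa)$. This defines $\spe_\kappa$. By symmetry we may suppose that
$\epsilon=+$. By Lemma \ref{le:nonzero}, $a_j^+(\omega)(v)\ne0$ for some
$\omega\in\cV$ and some $j$. The Lie derivatives along $D$ and $w^2D$ replace
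$a_j^+$ by $a_{j+1}^+$ and by $j(j-1)a_{j-1}^+$ respectively. So we can arrange
that $j=k$, and $\spe_\kappa$ is surjective.

(2) Evaluation at $x^\pm$ embeds the $\kappa$-part of $U_m/\ri V_m$ in
$\Lambda_\kappa^2$. We claim that the embedding is onto. Otherwise there is a
relation
\[
c_+f(v)(x^+)+c_-f(v)(x^-)=0\qquad(f\in U_m)
\]
with, say, $c_+\ne0$. Apply it to the functions $f=D^j\ri\omega$ for $j\ge0$ and
$\omega\in\cV$, which vanish at $z^-$. We find that $\omega(v)$ has zero germ at
$x^+$ for every $\omega$, contrary to Lemma \ref{le:nonzero}.

The kernel of $d\colon U_m/\ri V_m\to V_m/\partial V_m$ is the image of the
horizontal sections. So the image of $\Lambda_\kappa^2$ in $\cH_\kappa$ has
dimension $2-(2-r)=r$, and it is all of $\cH_\kappa$. If $r=1$, we take
$u=f_0(x^+)/f_0(x^-)$ for a non-zero horizontal section $f_0$. By (T2) this is a
value of the character $\Pi$, which has finite order.

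(3) Let $\sS$ be such a section. Fix $n$, and take $m$ as in Proposition
\ref{pr:finite}. Let $V\subset V_m$ be the Banach space $V_m$ in the Lubin--Tate
case, and the space $V(\rho)$ of \S\ref{ss:Dr} in the Drinfeld case, with
$\rho>\rho_{m+1}$. Then $V_{m+1}\to V_m$ factors through $V$, and
$V\to\cH_\kappa$ is continuous for $\kappa\in\cW_n$.

By \eqref{eq:flow}, the map $T\to\End(V)$ is locally analytic. So the distribution
algebra $\cO(\cW)$ acts continuously on $V$, with the function
$\kappa\mapsto\kappa(t)$ acting as $t$. This action extends to $R_{n'}$ for large
$n'\ge n$. We may also assume that $\cW_{n'}$ contains $\kappa'\ang j$ for all
$j\in\dZ$ and all characters $\kappa'$ in $(\Pi_m^\pm)^\vee$.

Represent $\sS$ over $\cW_{n'}$ at a level $m'>m$, and let
$\widetilde\sS\in V_{R_{n'}}$ be the image of the representative. Let
$\omega\in V$ be the image of $\widetilde\sS$ under the action map
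$V\widehat\otimes R_{n'}\to V$. Let $\ell$ be a continuous linear form on $V$ with
$\ell\circ t=\kappa(t)\ell$, where $\kappa\in\cW_{n'}$. Dirac distributions span a
dense subspace, so
\[
\ell(\omega)=\ell(\widetilde\sS(\kappa)).
\]
First take for $\ell$ the eigencomponents of the Taylor coefficients. By
hypothesis they vanish on $\widetilde\sS(\kappa)$, so $\omega=0$. Then take for
$\ell$ any linear form on $\cH_\kappa$ with $\kappa\in\cW_n$. It follows that
$\sS$ vanishes on $\cW_n$.
\end{proof}

\section{Construction of the $p$-adic $L$-function}

We define the universal torus period in \S\ref{ss:universal} and compare its
specializations with complex periods in \S\ref{ss:complex}. Theorems \ref{th:L}
and \ref{th:W} are deduced in \S\ref{ss:proofs}. The division by matrix
coefficient integrals follows \cite[\S4]{LZZ}.

\subsection{Universal torus periods}\label{ss:universal}

Fix $\phi^\p$, and work on the part of $\cX$ of a tame level $V^\p$ that fixes
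$\phi^\p$. The definition of $\Phi_t$ gives
\[
\Phi_{st}=\begin{cases}
\Phi_t&\text{if }s\in E^\times V^\p,\\
\omega_\pi(s)\Phi_t&\text{if }s\in\dA^{\infty\times},\\
s^{-1}\Phi_t&\text{if }s\in T.
\end{cases}
\]
So the section $\chi\mapsto\chi(t)[d\Phi_t]$ of $\cH^+$ depends only on the class
of $t$ in the finite group
$E^\times\dA^{\infty\times}\backslash\dA_E^{\infty\times}/TV^\p$.

\begin{definition}[Universal torus period]
Let $\sS(\phi^\p)$ be the average of $\chi(t)[d\Phi_t]$ over this finite group.
The averages are compatible as $V^\p$ shrinks, so they define a section over
$\cX$.
\end{definition}

\begin{proposition}\label{pr:values}
Let $\chi\in\cX$ have integral weight $k$. If $k\ne0$ has sign $\epsilon$, then
$\spe(\sS(\phi^\p)(\chi))=\sP^\epsilon(\,\cdot\otimes\phi^\p,\chi)$. If $k=0$ and
$\Lambda_{\chi_\p}\ne0$, the same holds for each of the maps $\spe^\epsilon$.
\end{proposition}

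\begin{proof}
Both sides lie in $\Lambda_{\chi_\p}$. So we may assume that this space is
non-zero and evaluate at a $\check\chi_\p^{-1}$-eigenvector $v$. For $k\ne0$ the
identity then follows from \eqref{eq:global} and \eqref{eq:period}.

Let $k=0$ and take $m$ large. Choose an open subgroup of $T$ that fixes $v$ and
$\chi$, and the classes of the $d\Phi_t$ in $V_m/\partial V_m$. Let $\Phi$ be the
average of $\chi(t)\Phi_t$ over a finite set of representatives modulo this
subgroup and $E^\times\dA^{\infty\times}V^\p$. The class of $d\Phi$ lies in the
$\chi_\p$-part of $V_m/\partial V_m$, and it equals $\sS(\phi^\p)(\chi)$. By
\eqref{eq:global},
\[
\Phi(v)(x^\pm)=\sP^\pm(v\otimes\phi^\p,\chi).
\]
By Theorem \ref{th:bundle}(2) and the relation $\partial=d\ri$, we have $d\Phi=df$
in $V_m$ for some $f\in U_m$. Apply Proposition \ref{pr:log} on the connected
components of the interiors of the covers on which $f$ is defined. It shows that
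$\Phi-f$ is constant on each of them, so it is a horizontal element of $U_m$.
By Proposition \ref{pr:finite}(3), we may therefore compute $\spe^\epsilon$ from
the values of $\Phi$ in place of those of $f$.
\end{proof}

\subsection{Comparison with complex torus periods}\label{ss:complex}

Fix $\iota\colon\dC_p\xrightarrow{\sim}\dC$. Let $B(\iota)\supset E$ be the
quaternion algebra over $F$ obtained from $\dB$ by splitting the place $\iota|_F$.
It uniformizes $X(\dC)$ by $(\dC\setminus\mathbb R)\times\dB^{\infty\times}$. We
have $\iota P^\epsilon=[\mathsf z^\epsilon,t_\epsilon]$, where $\mathsf z^\pm$ are
the fixed points of $E^\times$ and $t_\epsilon\in\dA_E^{\infty\times}$. The formal
coordinate $\iota w_\epsilon$ linearizes the action of $E^\times$. By uniqueness
it is a constant multiple $\mathsf w$ of
$(\mathsf z-\mathsf z^\epsilon)/(\mathsf z-\mathsf z^{-\epsilon})$.

For $\phi\in\pi^\pm$ the form $d\phi$ is algebraic. Given
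$g\in B(\iota)^\times(\dA)$, write the pullback of $\iota d\phi$ under
$\mathsf z\mapsto[g_\iota\mathsf z,g^\infty]$ near $\mathsf z^\epsilon$ as
\[
d\Bigl(\sum_{j\ge1}\varphi_\phi^{\epsilon,j}(g)\,\mathsf w^j/j!\Bigr).
\]
Then $\varphi_\phi^{\epsilon,1}$ is the usual automorphic form attached to the
cusp form $\iota d\phi$. The form $\varphi_\phi^{\epsilon,j}$ is obtained from it
by applying $j-1$ times the element of $\mathfrak{gl}_2(\dC)$ that acts as
$d/d\mathsf w$, which is the Shimura--Maass operator. By construction,
\[
\varphi_\phi^{\epsilon,j}(t_\epsilon t)=\iota\Theta_\epsilon^j(t^*\phi)
\qquad(t\in\dA_E^{\infty\times}).
\]
The forms with signs $\epsilon$ and $-\epsilon$ have opposite weights $\pm2j$ in
the discrete series of weight two. So for $\chi$ of integral weight $k\ne0$ and
sign $\epsilon$, there is a unique $\Omega_\iota(\chi)\in\dC^\times$ with
\begin{equation}\label{eq:ratio}
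\iota\check\chi(t_\epsilon^{-1}t_{-\epsilon})\,
\bigl(\varphi_{\phi_+}^{\epsilon,|k|},
\varphi_{\phi_-}^{-\epsilon,|k|}\bigr)_{\mathrm{Pet}}
=\Omega_\iota(\chi)\,\iota(\phi_+,\phi_-)_\pi
\qquad(\phi_\pm\in\pi^\pm).
\end{equation}

\begin{lemma}\label{le:complex}
For classical $\chi$ of weight $k\ne0$ and sign $\epsilon$, the number
$\iota\bigl(\sP^\epsilon(\phi_+,\chi)\sP^{-\epsilon}(\phi_-,\chi^{-1})\bigr)$ is
the product of $\iota\alpha^\natural(\phi_+,\phi_-;\chi)$ and the right-hand side
of \eqref{eq:interpolation}.
\end{lemma}

\begin{proof}
For the Tamagawa measure on $E^\times\dA^\times\backslash\dA_E^\times$, which has
volume two,
\[
\iota\sP^\epsilon(\phi_+,\chi)=\tfrac12\,\iota\check\chi(t_\epsilon)^{-1}
\int\varphi_{\phi_+}^{\epsilon,|k|}(t)\,\chi^{(\iota)}(t)\,dt,
\]
and likewise for $\phi_-$ and $\chi^{-1}$. By Waldspurger's formula
(\cite{Wal}, \cite[\S1.4]{YZZ}), the product of the two integrals is
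\[
\frac{C_E\,\zeta_F(2)\,L(1/2,\pi^{(\iota)},\chi^{(\iota)})}
{2\,L(1,\eta)\,L(1,\pi^{(\iota)},\Ad)}
\]
times the product of the local matrix coefficient integrals for the Petersson
pairing, normalized at the finite places only. At each archimedean place the
vectors are eigenvectors of a torus of volume one, so the integral is just the
local pairing. Now apply \eqref{eq:ratio}.
\end{proof}

\subsection{Proof of the main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{th:L}]
(1) Existence is Proposition \ref{pr:values}. The map from $T/F_\p^\times$ to
$E^\times\dA^{\infty\times}\backslash\dA_E^{\infty\times}/V^\p$ has finite kernel
and cokernel, so at each tame level $\cX\to\cW$ is finite \'etale. Let $\sS$ be a
section killed by all the maps $\spe$. For any function $h$, the trace of $h\sS$
to $\cW$ has the same property, so it is zero by Theorem \ref{th:bundle}(3).
Functions separate the points of a fibre, and hence $\sS=0$.

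(2) For $t\in\dA_E^{\infty\p\times}$ we have
$\sS(t^*\phi_\pm^\p)(\chi)=\chi(t)^{\mp1}\sS(\phi_\pm^\p)(\chi)$. By multiplicity
one, at each $\chi\in\cX(\pi)$ the bilinear map $\sS\otimes\sS$ is the non-zero
form $\alpha^{\natural\p}$ times a unique vector $\sL(\pi)(\chi)$. Near any point
we may choose vectors on which $\alpha^{\natural\p}$ does not vanish. So
$\sL(\pi)$ is analytic.

(3) Apply $\spe\otimes\spe$ to (2) and use (1). This gives
\begin{equation}\label{eq:product}
\sP^\epsilon(\phi_+,\chi)\,\sP^{-\epsilon}(\phi_-,\chi^{-1})=
L^\alg(\pi,\chi)\,\alpha^\natural(\phi_+,\phi_-;\chi).
\end{equation}
Comparison with Lemma \ref{le:complex} proves \eqref{eq:interpolation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:W}]
The first identity is Proposition \ref{pr:values}. For the second, apply
$\spe^\epsilon\otimes\spe^{\epsilon'}$ to Theorem \ref{th:L}(2).
\end{proof}

\section{Scalar $p$-adic $L$-functions}

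In this section we prove Theorem \ref{th:scalar} and Corollary \ref{co:false}. We
replace the period domain by a small disc around one CM point. The coinvariants
then have rank one, and the Gamma factor records where $d/dw$ fails to be
invertible on them.

\subsection{The Gamma factor}

The following lemma is the principle behind Morita's $p$-adic Gamma function
\cite{Mor}.

\begin{lemma}\label{le:morita}
Let $W$ be a nowhere vanishing analytic function on the closed unit disc, with
$W(0)=1$. There is an analytic function near $0$, with value $1$ at $0$, that
equals $\prod_{0\le i<l}W(i)$ at all positive integers $l$ divisible by a large
power of $p$.
\end{lemma}

\begin{proof}
We have $\|W-1\|<1$, so $\log W$ is a power series with bounded coefficients. The
coefficient of $l^n$ in the polynomial $\sum_{i<l}i^j$ is
$\frac1n\binom j{n-1}B_{j+1-n}$, where $B_i$ is a Bernoulli number. Its absolute
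value is at most $p/|n|$. So $\sum_{i<l}\log W(i)$ is a power series in $l$
without constant term, convergent for $|l|<1$.

Modulo any open subgroup of the principal units, the sequence $W(i)$ has
$p$-power period and its terms have $p$-power order. So the product tends to $1$
as $l\to0$. For small $l$ it is therefore the exponential of that series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:scalar}]
Choose a compact open subgroup $J\subset G$ containing $T$. The image of $x^+$ in
$\cM_J$ is fixed by $T$. The period map is \'etale, so it has a $T$-equivariant
section through this point over a small disc $Z=\{|w|\le\rho\}$. This gives a
patch with $T_Z=T$, which we can choose independently of $\pi$. Let $H_+$ be the
group of Proposition \ref{pr:wild} for $b=1$. Define $H_-$ in the same way at
$x^-$, and put $H_0=H_+\cap H_-$.

Put $\kappa=\check\chi_\p$, and let $v\in\Pi$ be a $\kappa^{-1}$-eigenvector. The
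vector $e_{H_+}v$ has the same eigencharacter, so it is a multiple of $v$. By
hypothesis $v$ is not fixed by $H_+$. Hence $e_{H_+}v=0$, and the representation
$\sigma$ of $J$ generated by $v$ is $1$-wild.

Let $n_0$ be the order of $\vartheta$, which is prime to $p$, and put $N=n_0p^n$
with $n$ large. For $j\in\dZ$ consider the disc in $\cW$ of characters
\[
t\mapsto\kappa(t)\ang j(t)\exp(s\log(t/t^c)),\qquad|s|\le|N|.
\]
They have weight $j+s$. The discs for $j$ and $j+N$ coincide, with $s$ shifted by
$N$. The $j$-th disc contains a smooth character only if $p^n\mid j$, and that
character is $\kappa\vartheta^j$.

Let $\cN_j$ be the module $\sfH(\cO(Z,\sigma),\cdot)$ on the $j$-th disc.
Multiplication by $dw$ identifies $\cN_{j-1}$ with $\sfH(\Omega(Z,\sigma),\cdot)$
on the $j$-th disc. So by Lemma \ref{le:toeplitz} each $\cN_j$ is finite free over
$\dC_p\langle s/N\rangle$. We have maps
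\[
w\colon\cN_{j-1}\to\cN_j,\qquad D=d/dw\colon\cN_j\to\cN_{j-1},
\]
and both composites are multiplication by $j+s$. Thus the rank of $\cN_j$ is
independent of $j$, and both maps are isomorphisms if $p^n\nmid j$.

Suppose that $p^n\mid j$. The cokernel of $w$ is the $\kappa\vartheta^j$-part of
$\sigma^\vee$. The cokernel of $D$ is the $\kappa\vartheta^j$-part of
$H^1(Z,\sigma)$. Their dimensions add up to the rank. If $h(j)=0$, then
$\kappa\vartheta^j$ occurs in $\Pi^\vee$, so $D$ is an isomorphism by Lemma
\ref{le:JL} and \eqref{eq:TS}. Taking $j=0$, we see that the rank is one. If
$h(j)=1$, then $\kappa\vartheta^j$ does not occur in $\sigma^\vee$, so $w$ is an
isomorphism.

Choose bases $f_j$ of $\cN_j$ with $f_{j+N}(s)=f_j(s+N)$. We have shown that for
all $j$,
\[
Df_j=(j+s)^{h(j)}\,\nu_j(s)\,f_{j-1},
\]
where the $\nu_j$ are units and $\nu_{j+N}(s)=\nu_j(s+N)$. For $j\ge0$, the linear
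form $\ell_j(f)=(D^jf)(v)(x^+)$ factors through the fibre of $\cN_j$ at $s=0$. We
have $\ell_j=\ell_{j-1}\circ D$ and $\ell_0\ne0$. Scale the bases so that
$\ell_0(f_0)=1$. Then
\[
\ell_k(f_k)=\Gamma_\chi(k)\prod_{j=1}^k\nu_j(0).
\]
Put $\nu=\prod_{j=k_0+1}^{k_0+N}\nu_j$ and choose $\Omega_+$ with
$\Omega_+^N=\nu(0)$. Apply Lemma \ref{le:morita} to $W(i)=\nu(iN)/\nu(0)$. For
$k\ge k_0$ congruent to $k_0$ modulo a suitable multiple of $N$, we obtain
\[
\ell_k(f_k)=\Gamma_\chi(k)\,\Omega_+^k\,g(k).
\]
Here $g$ is analytic near $k_0$, and $g(0)=1$ if $k_0=0$.

Now form the average of $\chi_k(t)[d\Phi_t|_\sigma]$ as in \S\ref{ss:universal}.
It is a section of $\sfH(\Omega(Z,\sigma),\cdot)$ near $\chi$. The map
$D\colon\cN_{k_0}\to\cN_{k_0-1}$ is invertible near $s=0$, because $k_0\ne0$ or
$h(k_0)=0$. So this section is $c(k)\,df_{k_0}$ for an analytic function $c$.
Taking the $k$-th Taylor coefficient and using \eqref{eq:global}, we get
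\[
\sP^+(v\otimes\phi^\p,\chi_k)=\Gamma_\chi(k)\,\Omega_+^k\,c(k)g(k)
\qquad(k>0).
\]
If $k_0=0$, form $\Phi$ as in the proof of Proposition \ref{pr:values}. Then
$d\Phi|_\sigma=d(c(0)f+\ri\beta)$ for a representative $f$ of $f_0(0)$ and some
$\beta\in\Omega(Z,\sigma)$. By Proposition \ref{pr:log} and the vanishing of
$H^0(Z,\sigma)$, we have $\Phi|_\sigma=c(0)f+\ri\beta$. Evaluation at $x^+$ gives
$\sP^+(v\otimes\phi^\p,\chi)=c(0)$. So the last display also holds for $k=0$.

The same argument applies to $\pi^-$, $\chi_k^{-1}$, $x^-$ and $1/w$. It yields a
constant $\Omega_-$ and the same factor $\Gamma_\chi$, since
$(\kappa\vartheta^j)^{-1}$ occurs in $\Pi$ exactly when $\kappa\vartheta^j$ occurs
in $\Pi^\vee$. Along our progression $\check\chi_{k,\p}=\kappa$, so
$\alpha_\p^\natural$ is constant and $\alpha^\natural$ is analytic in $k$. Choose
vectors on which it is non-zero at $k_0$. Multiply the two formulas, divide by
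$\alpha^\natural$ and use \eqref{eq:product}. This gives $\cL$, with
$\Omega_p=\Omega_+\Omega_-$, after we replace $N$ by a multiple larger than $k_0$.
The formula at $k=0$ extends to all vectors by multiplicity one.
\end{proof}

\subsection{Failure of interpolation without the Gamma factor}

\begin{proof}[Proof of Corollary \ref{co:false}]
Let $v\in\Pi$ be a $\kappa^{-1}$-eigenvector. By Lemma \ref{le:nonzero} there are
$\phi=v\otimes\phi^\p$ and $k_0\ge1$ with $\Theta_+^{k_0}(\phi)\ne0$. By finite
Fourier inversion, $\sP^+(\phi,\chi)\ne0$ for some $\chi$ of weight $k_0$. This
character is classical and has $\check\chi_\p=\kappa$. By Waldspurger's theorem
the central $L$-value is non-zero. So the function $\cL$ of Theorem
\ref{th:scalar} does not vanish at $k_0$.

Suppose that a function as in the statement exists, and divide it by $\cL$. We get
a nowhere vanishing analytic function $g$ on a disc $|k-k_0|\le|N|$, with
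$n_0\mid N$. It satisfies $g(k)=c\,\Omega^k\,\Gamma_\chi(k)^2$ for positive
$k\equiv k_0\bmod N$, where $c$ and $\Omega$ are non-zero. Hence on the whole disc
\[
\frac{g(k+N)}{g(k)}=\Omega^N\prod_{i=1}^N(k+i)^{2h(k_0+i)}.
\]
By hypothesis $h(1)=1$. By the Chinese remainder theorem there is $1\le i\le N$
with $k_0+i\equiv1\bmod n_0$ and $|k_0+i|\le|N|$. The right-hand side then
vanishes at the point $k=-i$ of the disc, and the left-hand side does not.
\end{proof}

\appendix

\section{Logarithms and analytic primitives}

We prove the compatibility used in Proposition \ref{pr:values}. It replaces
\cite[Appendix A]{LZZ}, where the domain has good reduction. The general
comparison between abelian and Berkovich integrals is in \cite[\S3]{KRZ}.

\begin{proposition}\label{pr:log}
Let $Z$ be a connected smooth analytic curve over $\dC_p$ without boundary. Let
$\Phi=\sum_ic_if_i^*\log_{\omega_A}$ for finitely many analytic maps
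$f_i\colon Z\to A^{\mathrm{an}}$. If $d\Phi=dg$ for an analytic function $g$ on
$Z$, then $\Phi-g$ is constant.
\end{proposition}

\begin{proof}
For each branch $\operatorname{Log}$ of the logarithm, Berkovich
\cite[Theorem 9.1.1]{Ber} defines integrals of closed one-forms along paths in
smooth analytic spaces. They are linear and functorial, and depend only on the
homotopy class of the path. They satisfy the fundamental theorem of calculus and
give $\operatorname{Log}$ on $\mathbb G_m$. It therefore suffices to find a branch
for which the integrals of $\omega_A$ on $A^{\mathrm{an}}$ are computed by
$\log_{\omega_A}$. Recall that $\log_{\omega_A}$ is the only locally analytic
homomorphism $A(\dC_p)\to\dC_p$ with differential $\omega_A$.

The field $M=\End^0(A)$ has degree $\dim A$. It acts on the rational character
group of the toric part of the reduction. So $A_{\dC_p}$ has good or totally
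degenerate reduction. In the first case $A^{\mathrm{an}}$ is simply connected. The
integral of $\omega_A$ from $0$ is then a homomorphism, and any branch will do.

In the second case $A^{\mathrm{an}}=\mathbb G_m^{\dim A}/\Xi$ for a lattice $\Xi$,
and $\omega_A=\sum_j\lambda_j\,dq_j/q_j$. The maps
$\sum_j\lambda_j\operatorname{Log}q_j$ and $\sum_j\lambda_j\operatorname{val}q_j$
from $\Xi\otimes\dQ$ to $\dC_p$ are $M$-linear, for the embedding by which $M$
acts on $\omega_A$. The space $\Xi\otimes\dQ$ is a line over $M$, and the second
map is non-zero. So we can choose the branch so that the first map is zero. Then
$\sum_j\lambda_j\operatorname{Log}q_j$ descends to $A(\dC_p)$, where it equals
$\log_{\omega_A}$.
\end{proof}

\end{document}
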